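\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[Pluricanonical direct images of K\"ahler families]
{Pluricanonical direct images of locally stable K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
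\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Consider a locally stable family of pairs over a complex manifold, K\"ahler locally over the base. We prove that the direct images of all its relative log pluricanonical sheaves, twisted by any semipositive line bundle, are locally free, and that they are nef when the base is compact. The total space need not be normal, and no minimal model is assumed or used. We also prove Fujino's semipositivity conjecture for compact K\"ahler manifolds fibered over projective varieties, and a logarithmic and twisted form of it for projective manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The semipositivity theorem of Fujita, Zucker, and Kawamata says that $f_*\omega_{X/Y}$ becomes a nef vector bundle after a suitable base change (see \cite{kawamata}). Fujino asked for the same property for all pluricanonical bundles at once.

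\begin{conj}[{\cite[Conjecture 1.5]{fujino}}]\label{conj}
For every surjective morphism $f\colon X\to Y$ of smooth projective varieties with connected fibers, one can find a smooth projective variety $Y'$ and a generically finite surjection $\tau\colon Y'\to Y$ such that $f'_*\omega^{\otimes m}_{X'/Y'}$ is locally free and nef for all $m\geq 1$. Here $f'\colon X'\to Y'$ is given by an arbitrary resolution $X'$ of the main component of $X\times_YY'$.
\end{conj}

Using a relative good minimal model of a weakly semistable reduction, he obtained:

\begin{thm}[{\cite[Theorem 1.6]{fujino}}]\label{thm-fujino}
Conjecture \ref{conj} is true if the geometric generic fiber of $f$ has a good minimal model.
\end{thm}

For the metric side of this theorem, see \cite{takayama}. Proofs of abundance and of the existence of minimal models have recently been announced in \cite{openai1,openai2}. Combined with Theorem \ref{thm-fujino}, they give Conjecture \ref{conj} as stated. We use neither of them, and we work in a setting where good minimal models need not exist.

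\begin{defn}[Locally stable morphisms]\label{def-ls}
Let $f\colon X\to Y$ be a proper morphism from a pure-dimensional complex space onto a connected complex manifold of dimension $n$, and let $\Delta$ be an effective $\mathbb Q$-divisor on $X$. We call $f\colon(X,\Delta)\to Y$ \emph{locally stable} if all fibers have dimension $\dim X-n$ and every $P\in Y$ is the center of coordinates $t_1,\dots,t_n$ such that $(X,\Delta+f^*H)$ is semi log canonical near $f^{-1}(P)$, where $H=\{t_1\cdots t_n=0\}$.
\end{defn}

Weakly semistable morphisms are locally stable. So are Koll\'ar's locally stable families over smooth varieties (see \cite[Theorem 4.54]{kollar-families}). Our main result is:

\begin{thm}[Main theorem]\label{main}
Let $f\colon(X,\Delta)\to Y$ be locally stable and locally K\"ahler, and let $L$ be a line bundle on $X$ with a smooth semipositive Hermitian metric. Then
$$
\cF_m:=f_*\bigl(\omega^{[m]}_{X/Y}(\lfloor m\Delta\rfloor)\otimes L\bigr)
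$$
is locally free for every $m\geq1$. If $Y$ is compact, then $\cF_m$ is nef.
\end{thm}

The base need not be K\"ahler, and no positivity of $K_{X/Y}+\Delta$ along the fibers is required. The method of Theorem \ref{thm-fujino} does not apply here even when $X$ is projective. Indeed, twisted adjoint divisors need not be abundant, and the canonical ring of a normal crossing surface need not be finitely generated (see \cite{kollar-two}).

For arbitrary fibrations we obtain two extensions of Conjecture \ref{conj}.

\begin{thm}\label{thm-alt}
Let $f\colon X\to Y$ be a surjective morphism with connected fibers from a compact complex manifold to a smooth projective variety.
\begin{itemize}
\item[(1)] If $f$ is locally K\"ahler, for example if $X$ is K\"ahler, then the conclusion of Conjecture \ref{conj} holds for $f$.
\item[(2)] Let $X$ be projective and let $\Sigma\subsetneq X$ be Zariski closed. Then $\tau$ and $X'$ can be chosen so that
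$$
f'_*\bigl(\omega^{\otimes m}_{X'/Y'}(\lfloor m\Delta'\rfloor)\otimes L'\bigr)
$$
is locally free and nef for every $m\geq1$, every semipositive line bundle $L'$ on $X'$, and every $\mathbb Q$-divisor $\Delta'$ with coefficients in $[0,1]$ whose components dominate $Y'$ and lie over $\Sigma$.
\end{itemize}
\end{thm}

In the Cartier case, the base in Theorem \ref{main} may be singular.

\begin{cor}\label{cor-normal}
Let $f\colon(X,\Delta)\to Y$ be a projective locally stable family, in the sense of \cite{kollar-families}, over a normal projective variety. If $m\geq1$, $m(K_{X/Y}+\Delta)$ is Cartier, and $L$ is semipositive, then $f_*(\cO_X(m(K_{X/Y}+\Delta))\otimes L)$ is locally free and nef.
\end{cor}

The closest earlier result is due to Fujino and Takayama \cite{fujino-takayama}. They treat the case $m=1$, $\Delta=0$ for weakly semistable locally K\"ahler morphisms, and they allow Nakano semipositive twists of any rank. For projective families under relative generation or semi-ampleness hypotheses, see \cite{fujino-moduli} and \cite{jiang}. For smooth and log smooth K\"ahler families, local freeness also follows from the recent extension theorems in \cite{lpwz,liu-wan,hu-liu,twisted}, in the cases they cover. Those theorems say in addition that every section on a special fiber extends. We neither use nor prove this.

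\begin{rem}\label{rem-limits}
Theorem \ref{main} needs the K\"ahler hypothesis: the twistor family of a K3 surface has $f_*\omega_{X/Y}\simeq\cO_{\mathbb P^1}(-2)$. Theorem \ref{thm-alt}~(1) becomes false if $Y$ is only assumed to be compact K\"ahler (see Example \ref{example}). The total space in that example is not K\"ahler. We have not been able to decide whether the analogue of Conjecture \ref{conj} holds when $X$ and $Y$ are both K\"ahler and $Y$ is not projective.
\end{rem}

\begin{say}[Outline of the proof of Theorem \ref{main}]
Following Viehweg \cite{viehweg} and Popa--Schnell \cite{popa-schnell}, we resolve the relative base locus and reduce to the direct image of an adjoint bundle on a normal crossing space. Residues filter this sheaf. We show that each graded piece is an orthogonal direct summand of a direct image to which the $L^2$ extension theorem applies.

A H\"older type argument, in the spirit of \cite{berndtsson-paun}, then shows that a section on a general fiber extends to a fixed neighborhood, with a bound in terms of its supremum norm. Local stability keeps the constant in this bound from growing polynomially. On the other hand, a local generator of the determinant has bounded supremum norm by the Hartogs theorem on a fiber product. These two facts force local freeness.

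The same estimate shows that the $L^2$ metrics on the graded pieces have zero Lelong numbers. As in \cite{takayama,fujino-fujisawa,fujino-takayama}, we can then apply Demailly's regularization. It shows that a number $c\geq0$ measuring the failure of nefness satisfies $c\leq\frac{m-1}{m}c$. This last step is a metric form of an argument of Viehweg.
\end{say}

Section \ref{sec2} contains the preliminaries, and Section \ref{sec3} studies the filtration by residues. Sections \ref{sec4} and \ref{sec5} prove the two halves of Theorem \ref{main}, followed by Corollary \ref{cor-normal}. Section \ref{sec6} proves Theorem \ref{thm-alt}.

Throughout, $n=\dim Y\geq1$, and $C$ denotes a positive constant which may change from line to line. When $Y$ is not compact, our assertions are local and we shrink $Y$ around a given point without comment.

\section{Preliminaries}\label{sec2}

\begin{say}[K\"ahler morphisms]
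A proper morphism is \emph{locally K\"ahler} if every point of the base has a neighborhood with K\"ahler preimage. This property is preserved by precomposition with projective morphisms. A line bundle is \emph{semipositive} if it has a smooth Hermitian metric with plurisubharmonic (psh) local weights. The resolutions that we construct are projective, and log resolutions are isomorphisms over the simple normal crossing (snc) locus (see \cite{bierstone-milman}). The fiber of a coherent sheaf $\cE$ at $y$ is written $\cE(y)$.
\end{say}

\begin{say}[Semi log canonical pairs]\label{say-slc}
Let $(X,\Delta)$ be semi log canonical. Let $\overline X$ be the normalization, $\overline S\subset\overline X$ the conductor, and $K_{\overline X}+\overline\Delta$ the pull-back of $K_X+\Delta$. Thus $(\overline X,\overline\Delta)$ is log canonical and $\overline S\leq\overline\Delta$. The normalization $\overline S{}^\nu$ of $\overline S$ has a natural involution $\iota$ over $X$. Since $X$ is $S_2$ and nodal in codimension one, the sections of $\omega^{[m]}_X(\lfloor m\Delta\rfloor)$ are the sections $s$ of $\omega^{[m]}_{\overline X}(\lfloor m\overline\Delta\rfloor)$ with $\iota^*\Res s=(-1)^m\Res s$ at the general points of $\overline S$ (cf.~\cite[Proposition 5.8]{kollar-sing}).
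\end{say}

\begin{say}[Nef vector bundles]
Let $\cE$ be a vector bundle on a compact complex manifold $Y$ with a Hermitian form $\theta_Y$. As in \cite{dps1}, $\cE$ is \emph{nef} if $\cO_{\mathbb P(\cE)}(1)$ has smooth metrics whose curvature has arbitrarily small negative part. This is the usual notion when $Y$ is projective.

Let $c(\cE)$ be the infimum of the $c\geq0$ for which $\cO_{\mathbb P(\cE)}(1)$ has a smooth metric with curvature $\geq-c\theta_Y$. Here we omit pull-backs, and we put $c(0)=0$. This number is finite, and $\cE$ is nef if $c(\cE)=0$. We identify a metric on $\cO_{\mathbb P(\cE)}(1)$ with a function $\varphi$ on $\cE^*\setminus0$ satisfying $\varphi(\lambda\xi)=\varphi(\xi)+\log|\lambda|^2$.
\end{say}

\begin{lem}[{cf.~\cite[Section 1]{dps1}}]\label{lem-nef}
{\rm(1)} If $c\geq0$ and $\cO_{\mathbb P(\cE)}(1)$ has a singular metric with curvature current $\geq-c\theta_Y$ and zero Lelong numbers, then $c(\cE)\leq c$.

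{\rm(2)} For an exact sequence $0\to\cE'\to\cE\to\cE''\to0$ of vector bundles, we have $c(\cE)\leq\max\{c(\cE'),c(\cE'')\}$.
\end{lem}

\begin{proof}
(1) Choose a smooth metric $\varphi_0$ such that $\theta:=\ddb\varphi_0+C\theta_Y$ is positive on $\mathbb P(\cE)$. Demailly's regularization theorem \cite[Main Theorem 1.1]{demailly} gives smooth metrics $\varphi_\varepsilon$ with curvature $\geq-c\theta_Y-\varepsilon\theta$. The curvature of $(\varphi_\varepsilon+\varepsilon\varphi_0)/(1+\varepsilon)$ is $\geq-(c+C\varepsilon)\theta_Y$.

(2) Take smooth metrics $\varphi'$ and $\varphi''$ with curvature $\geq-c\theta_Y$. Cover $Y$ by finitely many open sets $U_\alpha$ such that the sequence splits near $\overline U_\alpha$. In these splittings, the transition maps of $\cE^*$ have the form $(\xi',\xi'')\mapsto(\xi',\xi''+a_{\alpha\beta}\xi')$. Put $\varphi_\alpha=\max\{\varphi'(\xi'),\varphi''(\lambda\xi'')\}$ over $U_\alpha$.

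In the variables $(\xi',\lambda\xi'')$, the transition maps tend to the identity as $\lambda\to0$. So, given $\varepsilon>0$, we have $|\varphi_\alpha-\varphi_\beta|<\varepsilon$ for small $\lambda>0$. Fix functions $\chi_\alpha\in C^\infty_c(U_\alpha)$ with values in $[0,1]$ and $\max_\alpha\chi_\alpha=1$. Then $\max_\alpha(\varphi_\alpha+\varepsilon\chi_\alpha)$ is a continuous metric with curvature $\geq-(c+C\varepsilon)\theta_Y$, and (1) applies.
\end{proof}

We use the $L^2$ extension theorem with the optimal constant.

\begin{thm}[{\cite{guan-zhou}, \cite[Theorems 1.1 and 1.3]{cao}}]\label{OT}
Let $T\to U$ be a proper surjective morphism from a K\"ahler manifold to a Euclidean ball whose center $y$ is a regular value. Let $(N,h)$ be a line bundle on $T$ whose metric has semipositive curvature and analytic singularities, and is not identically infinite on any component of $T_y$. Write $\|\cdot\|$ for the fiberwise $L^2$ norm. Then every $u\in H^0(T_y,\omega_{T_y}\otimes N)$ of finite norm extends to $\widetilde u\in H^0(T,\omega_{T/U}\otimes N)$ with
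$$
\int_U\|\widetilde u\|^2\,d\lambda\leq\operatorname{vol}(U)\,\|u\|^2.
$$
\end{thm}

\begin{say}[Mild functions]\label{say-mild}
Let $t=(t_1,\dots,t_n)$ be coordinates centered at $P\in Y$. We call a measurable function $V\geq1$ \emph{mild at $P$} if $V|t|^{-2n+\varepsilon}$ is integrable near $P$ for every $\varepsilon>0$. Finite sums of mild functions are mild. \emph{A mild function cannot satisfy $V\geq C^{-1}|t|^{-a}$ almost everywhere near $P$ with $a>0$.}

If $K_T+\Gamma$ is $\mathbb Q$-Cartier on a normal variety $T$, then $\mu_\Gamma$ denotes a volume form locally comparable to $(\varpi\overline\varpi)^{1/l}$, where $\varpi$ generates $\cO_T(l(K_T+\Gamma))$.
\end{say}

\begin{lem}\label{lem-mild}
Let $g\colon T\to Y$ be proper and surjective, and put $H=\{t_1\cdots t_n=0\}$. Assume that $(T,\Gamma)$ is sub klt and $(T,\Gamma+g^*H)$ is sub log canonical near $g^{-1}(P)$. Let $j\geq0$ be a measurable function locally bounded by $C(1+|\log|\zeta||)^C$, with $\zeta\not\equiv0$ holomorphic. If $g_*(j\mu_\Gamma)=V_0\,d\lambda$, then $1+V_0$ is mild at $P$.
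\end{lem}

\begin{proof}
The pair $(T,\Gamma+(1-\varepsilon)g^*H)$ is sub klt for $0<\varepsilon<1$. Computing on a log resolution, we see that $V_0|t_1\cdots t_n|^{-2(1-\varepsilon)}$ is integrable near $P$. It remains to use $|t_1\cdots t_n|\leq|t|^n$.
\end{proof}

\section{The filtration by residues}\label{sec3}

A form with logarithmic poles has infinite $L^2$ norm, so Theorem \ref{OT} cannot be applied to it directly. In this section we show that the theorem can be applied to its highest residue. The harmonic theory goes back to Takegoshi \cite{takegoshi}. Its combination with residues along strata appears in \cite{ccm}, where injectivity theorems are proved for smooth metrics.

\begin{say}[Setting]\label{setting}
Let $Z$ be a pure-dimensional complex space with a divisor $D$ and a $\mathbb Q$-divisor $B$ which are locally given in a polydisc by
$$
Z=\{z_1\cdots z_p=0\},\quad D=\{z_{p+1}\cdots z_q=0\}|_Z,\quad B=\sum_{i>q}b_i\{z_i=0\}|_Z,
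$$
with $0\leq b_i<1$. We assume that the irreducible components of $Z$, $D$, and $B$ are smooth. A \emph{stratum} is an irreducible component of an intersection of components of $Z$ and $D$. Let $g\colon Z\to Y$ be a proper morphism to a connected manifold whose restriction to each stratum is surjective and locally K\"ahler. Let $N$ be a line bundle on $Z$ with a metric $h=e^{-\phi}$, where locally $\phi=\phi_0+\sum b_i\log|z_i|^2$ with $\phi_0$ smooth.

The strata properly contained in a stratum $T$ form an snc divisor $D_T$. The iterated residue gives an isomorphism $\Res_T\colon\omega_Z(D)|_T\simeq\omega_T(D_T)$, unique up to a sign, which we fix. Let $\mathcal I_k$ be the ideal of the union of the strata of codimension $k$. Put $\cK=\omega_{Z/Y}(D)\otimes N$ and $\cK_k=\mathcal I_{k+1}\cK$. Then $\cK_{-1}=0$, $\cK_k=\cK$ for large $k$, and
$$
\cK_k/\cK_{k-1}\simeq\bigoplus_{\operatorname{codim}T=k}\omega_{T/Y}\otimes N.
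$$
We consider the torsion-free sheaves
$$
W_k=g_*\cK_k,\qquad E_k=g_*(\cK_k/\cK_{k-1}),\qquad G_k=W_k/W_{k-1}\subset E_k.
$$
Let $Y^\circ$ be a dense Zariski open subset over which all $(T,D_T+\Supp B|_T)$ are relatively snc, all $E_k/G_k$ are locally free, and all $R^ig_*(\omega_T\otimes N)$ are locally free and commute with base change. Integration over the fibers gives a continuous Hermitian norm $\|\cdot\|$ on $E_k|_{Y^\circ}$, hence on $G_k|_{Y^\circ}$. For $s\in W_k(y)$, we write $\|s\|$ for the norm of its image in $G_k(y)$.
\end{say}

\begin{thm}\label{thm-split}
Assume that $h$ has semipositive curvature. Then, locally on $Y$, there is an $\cO_Y$-linear projection $\Pi\colon E_k\to G_k$ which is orthogonal at every point of $Y^\circ$.
\end{thm}

For the proof, we may assume that $Y$ is a ball with coordinates $t$ and that each stratum $T$ has a K\"ahler form $\theta$. We trivialize $\omega_Y$ by $dt=dt_1\wedge\dots\wedge dt_n$. Let $\cP_T$ be the sheaf on $Y$ of holomorphic $N$-valued $(\dim T-1)$-forms $v$ on $T$ such that
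\begin{equation}\label{eq-P}
dt_i\wedge v=0\ \text{ for all } i,\qquad \partial v=\partial\phi\wedge v\ \text{ outside }\Supp B.
\end{equation}
It is a torsion-free $\cO_Y$-module. The next lemma is a relative hard Lefschetz theorem in degree one. We include its proof, which follows \cite{takegoshi,dps2,wu}.

\begin{lem}\label{lem-HL}
The map $\cP_T\to R^1g_*(\omega_T\otimes N)$, $v\mapsto[\theta\wedge v]$, is surjective.
\end{lem}

\begin{proof}
Put $e=\dim T$. Represent a germ at $t=0$ by a smooth $\bar\partial$-closed $N$-valued $(e,1)$-form $\alpha$ near the closure of $T_1=\{|t|<r\}\subset T$. Let $\sigma_i$ be sections defining the components of $B|_T$, with small norms. The K\"ahler form
$$
\widehat\theta=C\theta-\ddb\log(r^2-|t|^2)-\sum_i\ddb\log(-\log|\sigma_i|^2)
$$
is complete on $T^*=T_1\setminus\Supp B$, and it gives finite volume to compact subsets of $T_1$. We use the metrics $\theta_\varepsilon=\theta+\varepsilon\widehat\theta$, $0<\varepsilon\leq1$, and $he^{-|t|^2}$. Since $\alpha$ has type $(e,1)$ and $b_i<1$, its $L^2$ norm is bounded independently of $\varepsilon$.

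Write the harmonic projection of $\alpha$ as $u_\varepsilon=\theta_\varepsilon\wedge v_\varepsilon$, where the $(e-1,0)$-form $v_\varepsilon$ is a constant multiple of $*u_\varepsilon$. By the Bochner--Kodaira--Nakano identity, $v_\varepsilon$ is holomorphic and the curvature term vanishes. This term dominates $\sum_i\|dt_i\wedge v_\varepsilon\|^2$. Together with $\bar\partial^*u_\varepsilon=0$, this gives \eqref{eq-P} for $v_\varepsilon$. A subsequence of $v_\varepsilon$ converges locally uniformly on $T^*$ as $\varepsilon\to0$. The limit $v$ is $L^2$ for $\theta$ by Fatou's lemma. Hence it extends to a section of $\cP_T$.

Let $\eta$ be a smooth $\bar\partial$-closed $N^{-1}$-valued $(0,e-1)$-form with compact support in $T_1$. Its pointwise norm is bounded independently of $\varepsilon$, so it is $L^2$. By completeness, $\alpha-u_\varepsilon$ lies in the closure of $\bar\partial C_c^\infty(T^*)$. Thus $\int(\alpha-u_\varepsilon)\wedge\eta=0$. For a neighborhood $O$ of $\Supp B$, we have
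$$
\int_O|u_\varepsilon\wedge\eta|\leq C\operatorname{vol}_{\theta_1}(O\cap\Supp\eta)^{1/2}.
$$
We may therefore pass to the limit, and $\int(\alpha-\theta\wedge v)\wedge\eta=0$. As $T_1$ is holomorphically convex, $H^1(T_1,\omega_T\otimes N)$ is Hausdorff (see \cite{prill}). Serre duality now gives $[\alpha]=[\theta\wedge v]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Since $G_0=E_0$, we assume $k\geq1$.

\setcounter{step}{0}
\begin{step}[A residue formula]
Let $v\in\cP_T$. Over $y\in Y^\circ$, we can write $v=dt\wedge v_y$, where $v_y$ is a holomorphic form of degree $\dim T_y-1$ on $T_y$. Let $a$ be a smooth section of $\omega_{T_y}(D_T)\otimes N$ such that $\bar\partial a$ is smooth with values in $\omega_{T_y}\otimes N$. We claim that
\begin{equation}\label{eq-stokes}
\int_{T_y}\bar\partial a\wedge\overline v_y\,e^{-\phi}
=\pm2\pi\sqrt{-1}\sum_{T'}\int_{T'_y}\Res a\wedge\overline v_y\,e^{-\phi},
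\end{equation}
where $T'$ runs over the components of $D_T$ and the sign depends only on the dimension. Both sides converge absolutely.

The form $\overline v_ye^{-\phi}$ is $\bar\partial$-closed outside $\Supp B$. Multiply it by $\chi_\varepsilon=\prod_i\chi(|\sigma_i|^2/\varepsilon)$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$, and apply the usual residue formula. The error term is $\int a\wedge\overline{\partial\chi_\varepsilon\wedge v_y}\,e^{-\phi}$. Comparing poles in \eqref{eq-P}, we see that $(dz_i/z_i)\wedge v_y$ is holomorphic whenever $b_i>0$. Hence $\partial\chi_\varepsilon\wedge v_y$ is uniformly bounded. The error tends to zero by dominated convergence, and \eqref{eq-stokes} follows.

The case where $a$ has no poles shows that integration against $\overline v_ye^{-\phi}$ is well defined on $H^1(T_y,\omega_{T_y}\otimes N)$. After multiplication by a power of $\sqrt{-1}$, the form
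$$
\langle v,v'\rangle_y=\int_{T_y}\theta\wedge v_y\wedge\overline{v'_y}\,e^{-\phi}
$$
is positive definite. It follows that the map in Lemma \ref{lem-HL} is an isomorphism. Thus $\cP_T$ is coherent, and it is a Hermitian vector bundle on $Y^\circ$. We put $\cP_j=\bigoplus_{\operatorname{codim}T=j}\cP_T$.
\end{step}

\begin{step}[Two adjoint maps]
Consider the connecting homomorphism
$$
\beta_j\colon g_*(\cK/\cK_j)\to R^1g_*(\cK_j/\cK_{j-1})=\cP_j,
$$
and let $\gamma_j$ be its restriction to $E_{j+1}$. The $T$-component of $\beta_j(a)$ is represented by $\bar\partial a_T$, where $a_T$ is patched from local holomorphic extensions of $a|_{D_T}$ to $T$ by a partition of unity.

Define $\rho_j\colon\cP_j\to E_{j+1}$ by $(\rho_jv)_{T'}=\sum_{T\supset T'}\pm v_T|_{T'}$. Here the sign compares $\Res_{T'}$ with the residue of $\Res_T$ along $T'$. Summing \eqref{eq-stokes} over $T$ gives
\begin{equation}\label{eq-adj}
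\langle\beta_j(a),v\rangle_y=\kappa\sum_{\operatorname{codim}T'=j+1}\int_{T'_y}\Res_{T'}a\wedge\overline{(\rho_jv)_{T'}}\,e^{-\phi},
\end{equation}
with a constant $\kappa\neq0$. In particular, after $\rho_j$ is multiplied by a constant, the $\cO_Y$-linear maps $\gamma_j$ and $\rho_j$ are adjoint at every point of $Y^\circ$.
\end{step}

\begin{step}[Projections]
Let $\Phi$ be $\rho_j\gamma_j$ or $\gamma_j\rho_j$. It is self-adjoint on $Y^\circ$. The coefficients of its characteristic polynomial are holomorphic and real, hence constant. So $\Phi$ is annihilated on $Y^\circ$ by a polynomial with simple real roots. By torsion-freeness, the same holds on $Y$. The projection onto $\ker\Phi$ along $\operatorname{im}\Phi$ is therefore a real polynomial in $\Phi$, and it is orthogonal on $Y^\circ$.

We obtain orthogonal projections $E_{j+1}\to\ker\gamma_j$ and $\Pi'\colon\cP_j\to\ker\rho_j$, with $\ker\Pi'\subset\operatorname{im}\gamma_j$. Taking $v=\Pi'\beta_j(a)$ in \eqref{eq-adj} shows that $\Pi'\beta_j(a)=0$. Hence
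\begin{equation}\label{eq-im}
\operatorname{im}\beta_j=\operatorname{im}\gamma_j.
\end{equation}
\end{step}

\begin{step}[Lifting]
It remains to prove $G_k=\ker\gamma_{k-1}$. The inclusion $\subset$ is clear. A germ $a\in\ker\gamma_{k-1}$ lifts to $g_*(\cK/\cK_{k-2})$. Suppose that it lifts to $a_j\in g_*(\cK/\cK_j)$, where $0\leq j\leq k-2$. By \eqref{eq-im}, we can subtract an element of $E_{j+1}$ so that $\beta_j(a_j)=0$. The result is still a lift of $a$, because $j+1<k$, and it lifts to $g_*(\cK/\cK_{j-1})$. We eventually reach a lift in $g_*\cK$, which necessarily lies in $W_k$.\qedhere
\end{step}
\end{proof}

Fix $P\in Y$ and generators $w_1,\dots,w_\ell$ of $W_k$ near $P$. For $s\in W_k(y)$, put
$$
|s|_k=\min\Bigl\{|a|\ :\ a\in\mathbb C^\ell,\ s=\sum a_iw_i(y)\Bigr\}.
$$
Other generators give a uniformly equivalent norm near $P$. We can now transfer to $G_k$ the extension property studied in \cite{hps}.

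\begin{cor}\label{cor-ext}
Assume that $h$ has semipositive curvature.
\begin{itemize}
\item[(1)] For $y\in Y^\circ$ near $P$, every $u\in G_k(y)$ has a lift $s\in W_k(y)$ with $|s|_k\leq C\|u\|$, where $C$ is independent of $y$.
\item[(2)] The logarithm of the dual norm is psh on the total space of $G_k^*|_{Y^\circ}$.
\end{itemize}
\end{cor}

\begin{proof}
(1) Fix a small $r>0$, and let $|t(y)|<r/2$. Theorem \ref{OT}, applied to the ball of radius $2r$ around $y$, extends $u$ to a section $\widetilde u$ of $E_k$ on $U=\{|t|<r\}$ with $L^2$ norm at most $C\|u\|$. Let $e_1,\dots,e_\nu$ generate $E_k$ on $U$. The map $\cO(U)^\nu\to E_k(U)$ is a continuous surjection of Fr\'echet spaces, and $h$ dominates a smooth metric. By the open mapping theorem, $\widetilde u=\sum a_ie_i$ with $|a_i|\leq C\|u\|$ on $\{|t|<r/2\}$. Then $u=\Pi u=\sum a_i(y)\Pi e_i(y)$. We obtain $s$ by replacing each $\Pi e_i$ with a fixed lift to $W_k$.

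(2) We use the argument of \cite{guan-zhou}. Let $\xi$ be a nowhere vanishing section of $G_k^*$ over a small disc in $Y^\circ$ with center $y$. Choose a unit vector $u\in G_k(y)$ with $|\xi(u)|=\|\xi(y)\|$. Extend it over the disc by Theorem \ref{OT} and apply $\Pi$. This gives a section $\widetilde u$ of $G_k$ for which the mean of $\|\widetilde u\|^2$ is at most $1$. Now average the inequality $\log\|\xi\|\geq\log|\xi(\widetilde u)|-\log\|\widetilde u\|$. By Jensen's inequality, the mean of $\log\|\xi\|$ is at least its value at $y$. Since the dual norm is continuous and Hermitian, (2) follows.
\end{proof}

\section{Local freeness of $\cF_m$}\label{sec4}

We first isolate a criterion, which will be used again in Section \ref{sec6}.

\begin{say}[Resolved models]\label{say-model}
Let $g\colon Z\to Y$ be proper, with $Z$ a normal crossing space as in \ref{setting}. Let $L$ be a semipositive line bundle on $Z$. Let $\Theta$ be a $\mathbb Q$-divisor with smooth components, locally of the form $\sum_{i>p}\vartheta_i\{z_i=0\}|_Z$ with $m\vartheta_i\in\mathbb Z$ and $\vartheta_i\leq1$. Let $D$ be the part of $\Theta$ with coefficient one and $\Theta^+$ its positive part. Put $M=\omega_{Z/Y}^{\otimes m}(m\Theta)\otimes L$. We call these data a \emph{resolved model} of $\cF:=g_*M$ if
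\begin{itemize}
\item[(a)] every stratum of $(Z,D)$ is surjective and locally K\"ahler over $Y$,
\item[(b)] $g^*\cF\to M$ is surjective, and
\item[(c)] $\cF=g_*(\omega_{Z/Y}^{\otimes m}(m\Theta^+)\otimes L)$.
\end{itemize}
In this situation, put
$$
N=\omega_{Z/Y}^{\otimes(m-1)}(\lceil(m-1)\Theta\rceil)\otimes L,\qquad B=\lceil(m-1)\Theta\rceil-(m-1)\Theta.
$$
Then $B$ and $D$ have no common component. Checking coefficients gives
$$
m\Theta\leq D+\lceil(m-1)\Theta\rceil\leq m\Theta^+.
$$
By (c), we have $\cF=g_*(\omega_{Z/Y}(D)\otimes N)$. Moreover,
\begin{equation}\label{eq-N}
N^{\otimes m}\simeq M^{\otimes(m-1)}\otimes L\otimes\cO_Z(mB).
\end{equation}
Thus a smooth metric on $M$ defines a metric $h$ on $N$ as in \ref{setting}, and $\cF$ is filtered by the sheaves $W_k$. By (b), local generators of $\cF$ give a semipositive metric on $M$ locally over $Y$. All smooth metrics on $M$ are comparable locally over $Y$. So Corollary \ref{cor-ext}~(1) holds for each of them.
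\end{say}

\begin{say}[Supremum norms]\label{say-sup}
Let $p\colon A\to Y$ be a proper morphism from a normal pure-dimensional space, all of whose fibers have dimension $d=\dim A-n$. Let $\mathcal A$ be a reflexive sheaf of rank one on $A$, with a generically bijective map $\mathcal A^{\otimes l}\to\mathcal B$ to a line bundle. Suppose that an injection $\cF\to p_*\mathcal A$ is given. Fix a continuous metric on $\mathcal B$. For a local section $s$ of $\cF$, put $|s|=|s^l|^{1/l}$, which is a continuous function on $A$. We call $|s|_\infty=\sup_{A_y}|s|$ a \emph{supremum norm} on $\cF(y)$. It is a seminorm, and $|s|_\infty\leq C|s|_k$ for $s\in W_k(y)$.
\end{say}

\begin{prop}\label{prop-free}
Let $\cF$ have a resolved model and a supremum norm. Assume that for every $P\in Y$ there is a function $V$, mild at $P$, such that
\begin{equation}\label{eq-hyp}
\|s\|^2\leq V(y)\,|s|_\infty^{1/m}\,|s|_k^{2-1/m}
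\end{equation}
for almost all $y$ near $P$, all $k$, and all $s\in W_k(y)$. Then all $W_k$ and $G_k$ are locally free. In particular, so is $\cF$.
\end{prop}

\begin{proof}
All inequalities below are asserted for almost all $y$ near $P$.

\setcounter{step}{0}
\begin{step}[Comparison of norms]
We show by induction on $k$ that, for some $e>0$,
\begin{equation}\label{eq-key}
|s|_k\leq CV^e|s|_\infty\qquad\text{for } s\in W_k(y).
\end{equation}
There is nothing to prove for $k=-1$. Given $s\in W_k(y)$, Corollary \ref{cor-ext} provides $s'\in W_k(y)$ with $s-s'\in W_{k-1}(y)$ and $|s'|_k\leq C\|s\|$. The inductive hypothesis and \eqref{eq-hyp} give
\begin{align*}
|s|_k&\leq|s'|_k+C|s-s'|_{k-1}\leq CV^e\bigl(|s|_\infty+\|s\|\bigr)\\
&\leq CV^{e+1/2}\,|s|_\infty^{1/(2m)}\,|s|_k^{1-1/(2m)}.
\end{align*}
This is \eqref{eq-key} with $e$ replaced by $m(2e+1)$.
\end{step}

\begin{step}[The determinant is bounded]
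Let $r>0$ be the rank of $W_k$, and let $\eta$ generate $(\bigwedge^rW_k)^{**}$ near $P$. For $I=(i_1,\dots,i_r)$, write $w_{i_1}\wedge\dots\wedge w_{i_r}=a_I\eta$. By Cramer's rule, the common zero set $Y_0$ of the holomorphic functions $a_I$ is exactly the locus where $W_k$ is not locally free. It has codimension at least two.

Let $A^{(r)}$ be the normalization of the $r$-fold fiber product of $A$ over $Y$. Its components have dimension at least $n+rd$, and its fibers have dimension at most $rd$. Hence the preimage of $Y_0$ has codimension at least two. For the same reason, the preimage of a nowhere dense analytic subset of $A$ under any projection is nowhere dense.

Let $A^\circ$ be the open set where $\mathcal A$ is invertible and $\mathcal A^{\otimes l}=\mathcal B$. For $x_1,\dots,x_r\in A^\circ_y$ and $a_I(y)\neq0$, put
$$
\eta(x_1,\dots,x_r)=a_I(y)^{-1}\det\bigl(w_{i_\mu}(x_\nu)\bigr)_{\mu,\nu}.
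$$
This does not depend on $I$. Its $l$-th power is a section of the line bundle $\mathcal B^{\boxtimes r}$ on a dense Zariski open subset of $A^{(r)}$, and it is locally bounded outside the preimage of $Y_0$. By normality, it is holomorphic everywhere. Therefore $|\eta(x_1,\dots,x_r)|\leq C$ over a neighborhood of $P$.
\end{step}

\begin{step}[Conclusion]
For general $y$, the set $A_y^\circ$ is dense in $A_y$. Choose points $x_1,\dots,x_r$ in it at which $|\eta|$ is at least half of its supremum on $(A_y^\circ)^r$. This supremum is positive by \eqref{eq-key}. Let $s_1,\dots,s_r$ be a basis of $W_k(y)$ with $|s_\mu|(x_\mu)=1$ and $s_\mu(x_\nu)=0$ for $\mu\neq\nu$. Cramer's rule gives $|s_\mu|_\infty\leq2$. Moreover, $\eta(y)=\lambda\,s_1\wedge\dots\wedge s_r$ with $|\lambda|\leq C$.

By \eqref{eq-key}, each $s_\mu$ is a combination of the $w_i(y)$ with coefficients bounded by $CV^e$. Expanding the exterior product, we get
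$$
1\leq CV(y)^{re}\max_I|a_I(y)|.
$$
If $P\in Y_0$, then $|a_I|\leq C|t|$ for all $I$, which contradicts the mildness of $V$. So $W_k$ is locally free at $P$.

Finally, suppose that a germ $s$ of $W_{k-1}$ is nonzero in $W_{k-1}(P)$ but zero in $W_k(P)$. Then $|s|_{k-1}\geq C^{-1}$ and $|s|_\infty\leq C|t|$. By \eqref{eq-key}, this again contradicts mildness. Hence $W_{k-1}$ is a subbundle of $W_k$, and $G_k$ is locally free.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of the local freeness in Theorem \ref{main}]
We show that $\cF_m$ is a direct summand of a sheaf $\cF$ which satisfies the assumptions of Proposition \ref{prop-free}. The construction is global when $Y$ is compact. We may assume $\cF_m\neq0$.

\setcounter{step}{0}
\begin{step}[Doubling]
We use the notation of \ref{say-slc}, and we avoid self-intersections by doubling (cf.~\cite[5.23]{kollar-sing}). Let $A=\overline X\sqcup\overline X$. On each copy, put $\mathcal A=\omega^{[m]}_{\overline X/Y}(\lfloor m\overline\Delta\rfloor)\otimes L$. Let $\cF\subset p_*\mathcal A$ be the coherent subsheaf of pairs $(s_1,s_2)$ with
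\begin{equation}\label{eq-glue}
\iota^*\Res s_2=(-1)^m\Res s_1.
\end{equation}
Exchanging $s_1$ and $s_2$ is an involution of $\cF$ with invariant part $\cF_m$. So $\cF_m$ is a direct summand of $\cF$. For sufficiently divisible $l$, the line bundle $\mathcal B=\cO(lm(K_{\overline X/Y}+\overline\Delta))\otimes L^{\otimes l}$ defines a supremum norm on $\cF$.
\end{step}

\begin{step}[Resolution]
Let $\widetilde Z=Z_1\sqcup Z_2$ be a log resolution of those components of $A$ on which some local section of $\cF$ is nonzero. Let $K_{\widetilde Z}+\widetilde\Delta$ be the pull-back of $K_X+\Delta$. We may assume that the local sections of $\cF$, viewed as meromorphic forms, generate an invertible sheaf
$$
\omega^{\otimes m}_{\widetilde Z/Y}(m\widetilde\Theta)\otimes L.
$$
We may also assume that $\Supp\widetilde\Theta\cup\Supp\widetilde\Delta$ is snc and that the strict transform of the conductor is smooth. We have $\widetilde\Theta\leq\widetilde\Delta$, and the coefficients of $\widetilde\Delta$ are at most one.

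Let $S_i\subset Z_i$ consist of the components of this strict transform with coefficient one in $\widetilde\Theta$. These are the components along which some section has nonzero residue. By \eqref{eq-glue}, $\iota$ induces a bimeromorphic map $S_1\dashrightarrow S_2$. We claim that it can be made an isomorphism.

Both $S_i$ are projective over $\overline S{}^\nu$. So there is a manifold $S$ with projective bimeromorphic morphisms $\pi_i\colon S\to S_i$ compatible with $\iota$. We choose it so that, for each $i$, the exceptional locus of $\pi_i$ and the preimage of the other components of our snc divisor form an snc divisor. There is a $\pi_i$-exceptional divisor which is $\pi_i$-ample. Hence $\pi_i$ is the blow-up of a subspace $\Lambda_i\subset S_i$ with exceptional preimage.

Blow up $Z_i$ along $\Lambda_i$. Locally, $Z_i$ is the product of $S_i$ and a disc with coordinate $x$, and the other components of the snc divisor are pulled back from $S_i$. Near the strict transform of $S_i$, the blow-up is then locally the product of $S$ and a disc with coordinate $x/\zeta$, where $\zeta$ defines $\pi_i^{-1}(\Lambda_i)$. So this strict transform is $S$, and the total transform of our divisor is snc near it. A log resolution which is an isomorphism near $S$ proves the claim.
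\end{step}

\begin{step}[Gluing]
Glue $Z_1$ and $Z_2$ along $S$. This gives a normal crossing space $Z$ over $X$, and a morphism $g\colon Z\to Y$. The divisor $(\widetilde\Theta-S)|_S$ is the same on both sides, because it is determined by the residues of the sections of $\cF$. Therefore $\widetilde\Theta-S$ descends to a divisor $\Theta$ as in \ref{say-model}. By \eqref{eq-glue}, the sections of $\cF$ are sections of $M$, and they generate $M$.

Conversely, take a section of $\omega^{\otimes m}_{Z/Y}(m\Theta^+)\otimes L$ and extend it by zero on the omitted components. Since $\overline\Delta$ is effective, we obtain a section of $\mathcal A$. It satisfies \eqref{eq-glue} along $S$. Along the rest of the conductor, its poles have order less than $m$, so both residues vanish. Hence it lies in $\cF$. This proves (b) and (c) in \ref{say-model}.
\end{step}

\begin{step}[The strata]
Regard a stratum $T$ of $(Z,D)$ as a submanifold of $\widetilde Z$. The divisors cutting it out have coefficient one in $\widetilde\Theta$, and hence in $\widetilde\Delta$. Adjunction gives snc divisors $\Theta_T\leq\Delta_T$ on $T$, and $D_T$ is the part of $\Theta_T$ with coefficient one.

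Let $P$ and $H$ be as in Definition \ref{def-ls}. Near $g^{-1}(P)$, the pair $(\widetilde Z,\widetilde\Delta+g^*H)$ is sub log canonical. So $g^*H$ restricts to a divisor on $T$, and $(T,\Delta_T+g^*H)$ is sub log canonical there.

Apply this to $P=g(z)$ for a general point $z\in T$. Near $z$, the fiber of $g|_T$ is smooth, and $g^*H$ has multiplicity at least $n$ along it. Log canonicity forces this fiber to have codimension $n$. Hence $g(T)=Y$, which proves (a).
\end{step}

\begin{step}[The estimate]
Let $T$ have codimension $k$. In local coordinates on $T$, write $\Theta_T=\sum\vartheta_i\{z_i=0\}$ and $\Delta_T=\sum\delta_i\{z_i=0\}$. Let $s\in W_k(y)$, and let $\sigma$ be the coefficient of $s|_{T_y}$ in a local frame of $M$. By \eqref{eq-N}, the integrand of $\|s\|^2$ is comparable to
$$
|\sigma|^2\prod_i|z_i|^{-2\vartheta_i}\,|dz/dt|^2.
$$
The generators of $W_k$ vanish on $D_T$ as sections of $M$. This gives the first of the following bounds, and the definition of $|s|_\infty$ gives the second:
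$$
|\sigma|\leq C|s|_k\prod_{\vartheta_i=1}|z_i|,\qquad
|\sigma|\leq C|s|_\infty\prod_i|z_i|^{-m(\delta_i-\vartheta_i)}.
$$
Raise them to the powers $2-1/m\geq1$ and $1/m$, and multiply. We get
$$
|\sigma|^2\prod_i|z_i|^{-2\vartheta_i}\leq C\,|s|_\infty^{1/m}|s|_k^{2-1/m}\prod_i|z_i|^{-2\gamma_i},
$$
where $\gamma_i=1/2$ if $\vartheta_i=1$, and $\gamma_i=(\vartheta_i+\delta_i)/2$ otherwise.

The divisor $\Gamma_T=\sum\gamma_i\{z_i=0\}$ has coefficients less than one, and $\Gamma_T\leq\Delta_T$. So Lemma \ref{lem-mild} applies to $(T,\Gamma_T)$. Summing the resulting mild functions over $T$ gives \eqref{eq-hyp}. By Proposition \ref{prop-free}, $\cF$ and $\cF_m$ are locally free.\qedhere
\end{step}
\end{proof}

\begin{rem}\label{rem-inj}
Suppose that $m(K_{X/Y}+\Delta)$ is Cartier. Then the restriction map
$$
\cF_m(P)\to H^0\bigl(X_P,\cO_X(m(K_{X/Y}+\Delta))\otimes L|_{X_P}\bigr)
$$
is injective for every $P\in Y$. Indeed, a germ $s$ vanishing on $X_P$ has $|s|_\infty\leq C|t|$. By \eqref{eq-key} and mildness, it must be zero in $\cF_m(P)$.
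\end{rem}

\section{Nefness of $\cF_m$}\label{sec5}

\begin{prop}\label{prop-nef}
In Proposition \ref{prop-free}, assume that $Y$ is compact. Then $\cF$ is nef.
\end{prop}

\begin{proof}
Take $c>c(\cF)$ and put $c'=\frac{m-1}{m}c$. The surjection $g^*\cF\to M$ defines a morphism $Z\to\mathbb P(\cF)$. So $M$ has a smooth metric with curvature $\geq-c\theta_Y$. By \eqref{eq-N}, the corresponding metric $h$ on $N$ has curvature $\geq-c'\theta_Y$. Let $\varphi(\xi)=\log\|\xi\|^2$ be the induced function on $G_k^*\setminus0$ over $Y^\circ$.

Near any point of $Y$, and for any $\varepsilon>0$, there is a smooth function $\psi$ with $c'\theta_Y\leq\ddb\psi\leq(c'+\varepsilon)\theta_Y$. Apply Corollary \ref{cor-ext} to $he^{-\psi}$. By (2), $\varphi+\psi$ is psh over $Y^\circ$. By (1), it is locally bounded above near every point of the vector bundle $G_k^*$. Hence $\varphi$ extends to a singular metric on $\cO_{\mathbb P(G_k)}(1)$ with curvature current $\geq-c'\theta_Y$.

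Let $\xi$ be a nowhere vanishing section of $G_k^*$ near $P\in Y$. By \eqref{eq-hyp}, we have $\|s\|^2\leq CV|s|_k^2$. Thus $\varphi(\xi)\geq-\log V-C$ almost everywhere. If the Lelong number of $\varphi$ at $\xi(P)$ were positive, then $\varphi(\xi)\leq a\log|t|+C$ for some $a>0$. This contradicts the mildness of $V$. So all Lelong numbers vanish.

Lemma \ref{lem-nef} gives $c(G_k)\leq c'$ for all $k$, and then $c(\cF)\leq c'$. Letting $c$ decrease to $c(\cF)$, we obtain
$$
c(\cF)\leq\frac{m-1}{m}\,c(\cF).
$$
Hence $c(\cF)=0$.
\end{proof}

\begin{proof}[Proof of the nefness in Theorem \ref{main}]
The sheaf $\cF$ constructed in Section \ref{sec4} is nef by Proposition \ref{prop-nef}, and $\cF_m$ is a direct summand of it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-normal}]
Let $\pi\colon Y'\to Y$ be a resolution. The pulled back family is locally stable, so its direct image $\cF'_m$ is a nef vector bundle by Theorem \ref{main}. Since $f$ is flat, there is, locally on $Y$, a map $\mathcal C^0\to\mathcal C^1$ of trivial bundles whose kernel computes the direct image after every base change. By Remark \ref{rem-inj}, $\cF'_m$ is a subbundle of $\pi^*\mathcal C^0$.

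On a complete curve, a nef subbundle of a trivial bundle is constant. So the associated map to the Grassmannian contracts the fibers of $\pi$, and it factors through the normal variety $Y$. Thus $\cF'_m$ is the pull-back of a vector bundle. This bundle is $\pi_*\cF'_m=\ker(\mathcal C^0\to\mathcal C^1)=\cF_m$. It is nef because its pull-back is nef.
\end{proof}

\section{Generically finite base changes}\label{sec6}

We recall semistable reduction for projective varieties.

\begin{thm}[{\cite{abramovich-karu}, \cite{alt}}]\label{thm-ss}
Let $p\colon A\to Y$ be a surjective morphism of smooth projective varieties with connected fibers, and let $\Sigma\subsetneq A$ be Zariski closed. Then there exist a generically finite surjection $Y_1\to Y$ from a smooth projective variety, a projective resolution $A_1$ of the main component of $A\times_YY_1$, and snc divisors on $A_1$ and $Y_1$ with the following properties. The morphism $A_1\to Y_1$ is toroidal for these divisors and flat with reduced fibers, and the divisor on $A_1$ contains the preimage of $\Sigma$.
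\end{thm}

Let $D_1$ be the horizontal part of the divisor on $A_1$. Locally, the morphism is given by products of disjoint sets of coordinates, and $D_1$ is defined by a product of further coordinates. Hence $(A_1,D_1)\to Y_1$ is locally stable. So is its pull-back to any smooth variety, by \cite[Theorem 4.54]{kollar-families}.

\begin{proof}[Proof of Theorem \ref{thm-alt}~{\rm(2)}]
Apply Theorem \ref{thm-ss} to $f$ and $\Sigma$, and take $Y'=Y_1$ and $X'=A_1$. Every $\Delta'$ in the statement satisfies $0\leq\Delta'\leq D_1$. So Theorem \ref{main} applies.
\end{proof}

Theorem \ref{thm-ss} does not apply to $f$ when $X$ is not algebraic. However, the space $A$ in \ref{say-sup} need not be bimeromorphic to $X$. We take it to be a semistable model of the algebraic reduction.

\begin{proof}[Proof of Theorem \ref{thm-alt}~{\rm(1)}]
After a modification of $X$, we have $f=p\circ q$, where $q\colon X\to A$ has connected fibers, $A$ is smooth and projective, and all meromorphic functions on $X$ come from $A$. Since $A$ is projective, the direct image of any line bundle by $q$ has rank at most one. We may assume that $q_*\omega_{X/A}^{\otimes b}\neq0$ for some $b\geq1$, since otherwise all the sheaves in question vanish. Fix a nonzero rational section $\Omega$ of this sheaf.

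\setcounter{step}{0}
\begin{step}[A fiber integral]
Let $\widetilde X$ be an equivariant resolution of the cyclic cover of $X$ defined by $\Omega^{1/b}$. The form $\Omega^{1/b}$ is $L^2$, hence holomorphic, on the general fibers of $\widetilde X\to A$. It generically spans its eigensheaf in the direct image of $\omega_{\widetilde X/A}$, because the ratio of two rational sections of this eigensheaf is a meromorphic function on $X$.

After modifying $A$ and $X$, we find an snc divisor $\Sigma\subset A$ such that, over $A\setminus\Sigma$, both $X$ and $\widetilde X$ are smooth families and $\Omega$ is holomorphic and nonzero on every fiber. The eigensheaf is an orthogonal summand of the top Hodge bundle of a variation of Hodge structure on $A\setminus\Sigma$. This variation is polarizable over $\mathbb R$ locally on $A$, and its local monodromies are quasi-unipotent.

By the nilpotent orbit theorem and the norm estimates in \cite{schmid,cks} (see also \cite{fujino-fujisawa}), there is a $\mathbb Q$-divisor $\Xi$ supported on $\Sigma$ such that, locally on $A$,
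\begin{equation}\label{eq-hodge}
\int_{X_a}(\Omega\overline\Omega)^{1/b}=|\zeta_\Xi(a)|^2\,j(a),\qquad j^{\pm1}\leq C(1+|\log|\zeta_\Sigma||)^C.
\end{equation}
Here $\zeta_\Xi$ and $\zeta_\Sigma$ are local equations, possibly multivalued. The function $-\log j$ is psh outside $\Sigma$ by \cite{griffiths}. The maximum principle for $-\log j+\varepsilon\log|\zeta_\Sigma|$ on a polydisc shows that it is locally bounded above. Thus $j\geq C^{-1}$.
\end{step}

\begin{step}[The base change]
Apply Theorem \ref{thm-ss} to $p$ and $\Sigma$. Choose a smooth birational model $Y_2\to Y_1$ and a resolution $X_2$ of the main component of $X\times_YY_2$ such that $X_2\to Y_2$ is smooth outside an snc divisor with snc preimage. By \cite[Theorem 17]{kawamata}, there is a finite cover $Y'\to Y_2$, with $Y'$ smooth, whose ramification indices along this divisor are divisible by all multiplicities in its pull-back to $X_2$. We note that $Y'$ does not depend on $m$.

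Let $p'\colon(A',D')\to Y'$ be the pull-back of $(A_1,D_1)$, and let $\pi\colon A'\to A$ be the induced map. Then $p'$ is locally stable, $A'$ is normal and Gorenstein, and $D'$ is Cartier. Moreover, $(A',(1-\varepsilon)D')$ is klt for $0<\varepsilon\leq1$, since the log canonical centers of a locally stable family dominate the base. We choose $X'$ locally K\"ahler over $Y'$, with a morphism $q'\colon X'\to A'$, and put $\cF=f'_*\omega^{\otimes m}_{X'/Y'}$.

Let $t_1$ define a prime divisor on $Y'$ near a general point of it. By the choice of $Y'$, the divisor of $t_1$ on the normalization of $X_2\times_{Y_2}Y'$ is reduced. It gives a log canonical pair by the ramification formula, and its complement is smooth. So every local section $s$ of $\cF$ satisfies
\begin{equation}\label{eq-codim1}
\int(s\overline s)^{1/m}\,|t_1|^{-2(1-\varepsilon)}\,|dt|^2<\infty\qquad(\varepsilon>0)
\end{equation}
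over a neighborhood of that point.
\end{step}

\begin{step}[A supremum norm]
Assume $\cF\neq0$, and choose a nonzero rational section $\Omega_m$ of $q_*\omega_{X/A}^{\otimes m}$. Then $\Omega_m^b=u\Omega^m$ for a rational function $u$ on $A$. Every local section of $\cF$ has the form $s=\Omega_m\otimes\alpha$, where $\alpha$ is a meromorphic section of $\omega_{A'/Y'}^{\otimes m}$. For $s\neq0$, put
$$
R_s=\ddiv\alpha+\tfrac1b\ddiv\pi^*u+m\pi^*\Xi.
$$
By \eqref{eq-hodge}, the push-forward of $(s\overline s)^{1/m}|dt|^2$ to $A'$ is locally comparable to $|\zeta_{R_s}|^{2/m}j\mu_0$.

Let $F$ be a prime divisor on $A'$. There are three cases.
\begin{itemize}
\item If $F$ is vertical, then it maps onto a divisor of $Y'$. So \eqref{eq-codim1} and $j\geq C^{-1}$ give $\ord_FR_s\geq0$.
\item If $F$ is horizontal and not in $D'$, then it does not lie over $\Sigma$. Since $s^b=\Omega^m\otimes u\alpha^b$ is holomorphic, $\ord_FR_s\geq0$.
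\item If $F\subset D'$, then the local integrability of $(s\overline s)^{1/m}|dt|^2$ gives $\ord_FR_s>-m$.
\end{itemize}
These orders have bounded denominators. Hence there is $\Gamma=(1-\varepsilon)D'$, with $0<\varepsilon<1$, such that $R_s+m\Gamma\geq0$ for all $s$. In other words, $s\mapsto\alpha$ embeds $\cF$ in $p'_*\cO_{A'}(\lfloor Q\rfloor)$, where
$$
Q=m(K_{A'/Y'}+\Gamma+\pi^*\Xi)+\tfrac1b\ddiv\pi^*u
$$
is $\mathbb Q$-Cartier. This defines a supremum norm on $\cF$. By Lemma \ref{lem-mild} for $(A',\Gamma)$, near each point of $Y'$ we have
$$
\int_{X'_y}(s\overline s)^{1/m}\leq V(y)\,|s|_\infty^{2/m}
$$
almost everywhere, with $V$ mild.
\end{step}

\begin{step}[Conclusion]
A log resolution $Z\to X'$ of the relative base ideal of $\omega^{\otimes m}_{X'/Y'}$ gives a resolved model of $\cF$ with $\Theta\leq0$. Thus $D=0$ and $W_0=\cF$. Let $\sigma$ be the coefficient of $s$ in a frame of $M$. The integrand of $\|s\|^2$ is comparable to $|\sigma|^{2-2/m}(s\overline s)^{1/m}$, and $|\sigma|\leq C|s|_0$. Therefore
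$$
\|s\|^2\leq CV|s|_\infty^{2/m}|s|_0^{2-2/m}\leq CV|s|_\infty^{1/m}|s|_0^{2-1/m}.
$$
By Propositions \ref{prop-free} and \ref{prop-nef}, $\cF$ is locally free and nef.\qedhere
\end{step}
\end{proof}

The projectivity of $Y$ provided the ramified cover in the proof above. Our last example shows that such a cover may fail to exist over a K\"ahler base.

\begin{ex}\label{example}
Let $Y$ be a K3 surface whose Picard group is generated by a smooth rational curve $E=\{\sigma=0\}$. Then $E$ is the only curve on $Y$. Let $\cO_Y(E)^\times$ be the complement of the zero section, and put
$$
X=\{(z,w)\in\mathbb C\times\cO_Y(E)^\times : z^2w=\sigma\}\big/\bigl((z,w)\sim(2z,w/4)\bigr).
$$
This is a compact manifold, and $f\colon X\to Y$ is an elliptic fibration with double fibers along $E$. Locally over $Y$, it is a finite free quotient of the product of a Stein manifold and an elliptic curve. So $f$ is locally K\"ahler. The form $dw/w$ shows that $\omega_{X/Y}^{\otimes2}\simeq f^*\cO_Y(E)$.

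Every generically finite surjection $\tau\colon Y'\to Y$ from a compact connected manifold is bimeromorphic. Indeed, its Stein factorization is \'etale over $Y\setminus E$. The Galois closure, of degree $d$, extends to a finite normal cover of the nodal surface obtained by contracting $E$. If it were ramified at the node, it would be a smooth surface with trivial canonical bundle and Euler number $22d+d/2$. This is impossible, since such a surface has Euler number $0$ or $24$. So the cover is \'etale, and $d=1$ because $Y$ is simply connected.

Consequently, if $f'_*\omega^{\otimes2}_{X'/Y'}$ is invertible, then it differs from $\tau^*\cO_Y(E)$ by an exceptional divisor. It has degree $-2$ on the effective divisor $\tau^*E$, so it is not nef.
\end{ex}

\end{document}
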